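\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}[1]{\mathsf{#1}}
\newcommand{\bangle}[1]{\langle #1\rangle}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\be}[1]{\begin{equation}\label{#1}}
\newcommand{\ee}{\end{equation}}

\title[Self-consistent very weak confinement]{Self-consistent very weak confinement: intermediate asymptotics and the critical collapse rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the planar Vlasov-Poisson-Fokker-Planck system and a family of scattering models, with no external potential and no smallness or symmetry assumption. Below the critical mass $8\pi$, and for any mass in the repulsive case, solutions with finite second moments approach the self-similar solution of the diffusion limit at an algebraic rate. At the critical mass the diffusion limit predicts the wrong scale: all such solutions concentrate at the scale $\sqrt{\beta\log\log t/\log t}$, where $\beta$ is explicit and depends only on the collision operator.
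\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

This paper is about the competition between diffusion and a logarithmic potential in a kinetic equation, when the potential is created by the particles themselves. For the given potential $\gamma\log\bangle x$, where $\bangle x:=\sqrt{1+|x|^2}$, $d\ge3$ and $0\le\gamma<d$, E.~Bouin, J.~Dolbeault and C.~Schmeiser proved in~\cite{BDS} that the kinetic equation obeys the same decay estimate as its diffusion limit. The main physical source of such potentials is the Poisson equation in the plane. For this nonlinear problem, we find when the diffusion wins and whether the diffusion limit describes large times correctly.

\medskip We consider, for $(x,v)\in\R^2\times\R^2$, the system
\be{eq:kin}
\partial_tf+v\cdot\nabla_xf-\nabla_xV\cdot\nabla_vf=\op Lf\,,\quad V=\gamma\,U_\rho\,,\quad U_\rho:=\log|\cdot|*\rho\,,\quad\rho:=\int f\,dv\,.
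\ee
Here $f$ is a probability density. If $\gamma>0$, the force is attractive and $2\pi\gamma$ is the mass in the usual normalization $\Delta V=\rho$. If $\gamma<0$, the force is repulsive. With $M(v):=(2\pi)^{-1}e^{-|v|^2/2}$, the collision operator is either
\begin{enumerate}
\item[(a)] the \emph{Fokker-Planck operator} $\op Lf=\nabla_v\cdot(\nabla_vf+v\,f)$, and then we set $a=1$, or
\item[(b)] the \emph{scattering operator} of J.~Keilson and J.~Storer~\cite{KS}, with $a\in(0,1)$,
\[
\op Lf=\frac1{1-a}\left(\int M\Big(\frac{v-a\,v'}{\sqrt{1-a^2}}\Big)\,\frac{f(v')\,dv'}{1-a^2}-f\right).
\]
\end{enumerate}
All these models have the same formal diffusion limit,
\be{eq:KS}
\partial_t\rho=\Delta\rho+\gamma\,\nabla\cdot(\rho\,\nabla U_\rho)\,,
\ee
which is the \emph{Keller-Segel equation} if $\gamma>0$. We assume that the initial datum satisfies
\[
{\bf(H)}\quad0\le f_0\in\mathrm L^\infty,\quad\iint f_0=1\,,\quad\iint\big(|x|^2+|v|^2\big)\,f_0<\infty\,,\quad\iint(x+v)\,f_0=0\,.
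\]
The last condition only fixes the origin. By a \emph{solution} we mean a nonnegative distributional solution $f\in\mathrm C(\R^+;\mathrm L^1)$ such that $f$ and $\rho$ are bounded on bounded time intervals. Solutions exist for every $\gamma$ if $\bangle v^kf_0$ is bounded for some $k>2$: see~\cite{NPT,Degond,VO} and Section~\ref{Sec:Notations}. Convergence is measured by the relative entropy $\op H[p|q]:=\int p\log(p/q)$, which controls $\frac12\,\|p-q\|_1^2$.

For $\gamma<4$, there is a unique probability density $n_\star$ with finite entropy and second moment such that
\be{eq:profile}
\nabla n_\star+\gamma\,n_\star\,\nabla U_{n_\star}+y\,n_\star=0\,,\quad y\in\R^2\,,
\ee
see~\cite{BDP,BKLN} and Appendix~\ref{App:B}. It is the profile of the self-similar solution of~\eqref{eq:KS}. Our first result is on \emph{intermediate asymptotics}.

\begin{theorem}\label{thm:sub} Let $\gamma<4$ and assume {\rm(H)}. For any solution $f$ of~\eqref{eq:kin} with initial datum $f_0$, there are $C>0$ and $\zeta>0$ such that
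\[
\forall\,t\ge0\,,\quad\op H\big[f(t)\,\big|\,u_\star(t)\,M\big]\le C\,(1+t)^{-\zeta}\,,\quad\mbox{where}\quad u_\star(t,x):=\frac1{1+2t}\;n_\star\Big(\frac x{\sqrt{1+2t}}\Big)\,.
\]
\end{theorem}

The proof is in Section~\ref{Sec:Sub}. We do not compute the optimal $\zeta$. The diffusion wins even if $2<\gamma<4$, although $e^{-V}$ is then integrable at each time. The range $\gamma<4$ is sharp: for $\gamma>4$, the identity~\eqref{Conservation} below forces $\iint\log|x-y|\,\rho(x)\rho(y)$ to tend to $-\infty$.

\medskip Our main result concerns the threshold $\gamma=4$, that is, the mass $8\pi$. In that case~\eqref{eq:kin} has the stationary solutions $h_{\mu,z}(x)\,M(v)$, where
\[
h_{\mu,z}(x):=\frac{\mu^2}{\pi\,(\mu^2+|x-z|^2)^2}\,,\quad\mu>0\,,\quad z\in\R^2\,.
\]
Their second moment is infinite.

\begin{theorem}\label{thm:crit} Let $\gamma=4$, assume {\rm(H)} and define
\[
\lambda_\star(t):=\sqrt{\beta\;\frac{\log\log t}{\log t}}\quad\mbox{with}\quad\beta:=\frac4{1+a}\,.
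\]
Then any solution $f$ of~\eqref{eq:kin} with initial datum $f_0$ satisfies
\[
\lim_{t\to+\infty}\op H\big[f(t)\,\big|\,h_{\lambda_\star(t),0}\,M\big]=0\,.
\]
Moreover, with the constant $\mathcal C_0$ given in terms of $f_0$ by~\eqref{Conservation},
\[
\int|x|^2\,\rho(t,x)\,dx=\beta\,\big(\log\log t-\log\log\log t\big)+\mathcal C_0-\beta\,(2+\log\beta)+o(1)\,.
\]
\end{theorem}

The proof is in Section~\ref{Sec:Crit}. For the Fokker-Planck operator, $\beta=2$. The solutions of~\eqref{eq:KS} behave differently: their second moment is conserved, and they concentrate at a scale of order $(\log t)^{-1/2}$ with a prefactor which depends on the initial datum. In~\eqref{eq:kin}, the second moment diverges, the concentration is slower, and the prefactor is independent of the initial datum. It depends instead on the relaxation rate $1+a$ of the kinetic energy, which is absent from~\eqref{eq:KS}.

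\medskip Let us review earlier work, starting with~\eqref{eq:KS}. Below the critical mass, convergence to self-similarity is due to A.~Blanchet, J.~Dolbeault and B.~Perthame~\cite{BDP}, with sharp rates in~\cite{CD,EM}. At the critical mass, concentration in infinite time was proved in~\cite{BCM}. The scale $(\log t)^{-1/2}$ was predicted in~\cite{CS} and obtained near special solutions in~\cite{GM,DDDMW}. General data with finite second moment were treated recently by F.~Buseghin and C.~Collot~\cite{BC}. Their theorem is the closest analogue of Theorem~\ref{thm:crit}, but we do not use it.

For the Vlasov-Poisson-Fokker-Planck system, free energy methods go back to~\cite{BD,Dolbeault}. Self-similar asymptotics are studied in~\cite{CSV,Carpio,Kagei}, in regimes where the field is asymptotically negligible, which never happens in~\eqref{eq:kin} if $\gamma\neq0$. Hypocoercivity gives rates with a confining potential or on a torus, for linearized or perturbative problems~\cite{HT,HR,ADLT,GH}. The planar diffusion limit is justified on bounded time intervals in~\cite{Goudon}, and virial relations with inertia are derived in~\cite{CS}. We do not know of a published result on the asymptotic profile or scale of large solutions of~\eqref{eq:kin}.

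\medskip The $\mathrm L^2$ method of~\cite{DMS,BDMMS,BDS} is not available here. The only uniform bounds are of entropy type, and the a priori bound on $\|f(t)\|_\infty$ grows exponentially. In Section~\ref{Sec:Hypo}, we apply the idea of~\cite{DMS} to the entropy of a mollified density, at each scale separately. Each dyadic scale costs one multiple of the dissipation, and only $O(t)$ scales matter at time $t$. This loss is affordable because the dissipation is integrable in time. At the critical mass, an explicit test function then reduces the dynamics to a scalar Volterra equation. The functional inequalities and the analysis of this equation are given in the appendices.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Free energy and moment estimates}

From now on, $\gamma\le4$, {\rm(H)} holds and $f$ is a solution. The letters $C$ and $c$ denote positive constants, possibly used as exponents, which may depend on $\gamma$, $a$ and $f$ but not on time.

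\subsection{Notations and elementary computations}\label{Sec:Notations}

For functions on $\R^2$, let
\[
\op S[n]:=\int n\log n\,,\quad\op I[n]:=\int\frac{|\nabla n|^2}n\,,\quad\op W[n]:=\iint\log|x-y|\,n(x)\,n(y)\,dx\,dy\,.
\]
Recall that $\op W[g]\le0$ if $\int g=0$. For a probability density $n$ with $\int n\log\bangle x<\infty$, the logarithmic Hardy-Littlewood-Sobolev inequality~\cite{CL,Beckner} is
\be{logHLS}
\Def[n]:=\op S[n]+2\,\op W[n]+1+\log\pi\ge0\,,
\ee
with equality exactly for the functions $h_{\mu,z}$. We define the \emph{scale} of $n$ by $\lambda[n]:=\exp(\op W[n]-\frac12)$, so that $\lambda[h_{\mu,z}]=\mu$. The usual Hardy-Littlewood-Sobolev inequality gives
\be{HLS}
\int n\,\big(|\cdot|^{-1}*n\big)^2\le C\,\|n\|_2\,\|n\|_{4/3}^2\le C\,\|n\|_2^2\,.
\ee
For probability densities $p$ and $q$, we use the entropy inequality and the weighted Pinsker inequality of~\cite{BV},
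\begin{align}
\int\xi\,p&\le\op H[p|q]+\log\int e^\xi\,q\,,\label{Entropy}\\
\int|\xi|\,|p-q|&\le\Big(\tfrac32+\log\int e^{2|\xi|}\,q\Big)\Big(\sqrt{\op H[p|q]}+\tfrac12\,\op H[p|q]\Big)\,.\label{Pinsker}
\end{align}

On bounded time intervals, $\nabla V$ is bounded in $\mathrm L^\infty\cap\mathrm W^{1,p}_{\rm loc}$ for all $p<\infty$. Hence $f$ is the renormalized solution~\cite{DL2} of a linear equation with a bounded force, and the usual moment and entropy computations are valid. In particular
\be{Linfty}
\|f(t)\|_\infty\le e^{Ct}\,\|f_0\|_\infty\,.
\ee
In case (b), this holds because the gain term is bounded on $\mathrm L^\infty$.

We also recall the classical a priori estimate behind global existence, which applies to both operators. If $Z:=\|\bangle v^kf\|_\infty$ with $k>2$, then $\|\nabla V\|_\infty^2\le C\,\|\rho\|_\infty\le C\,\|f\|_\infty^{1-2/k}Z^{2/k}$, and the maximum principle gives
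\[
Z'\le C\,Z+C\,\|\nabla V\|_\infty\,\|f\|_\infty^{1/k}\,Z^{1-1/k}\le C\,\big(1+\|f\|_\infty^{1/2}\big)\,Z\,.
\]

Let $j:=\int v\,f\,dv$ and $P:=\int(v\otimes v-\op{Id})\,f\,dv$. Since $\int v\,\op Lf\,dv=-j$, we have
\be{Moments}
\partial_t\rho+\nabla\cdot j=0\,,\quad\partial_tj+\nabla\rho+\nabla\cdot P+\gamma\,\rho\,\nabla U_\rho+j=0\,.
\ee
With {\rm(H)}, this implies $\int x\,\rho=O(e^{-t})$. Given a vector field $u(x)$, we set
\[
\mathcal J_u(t,x):=\int f\,\log\frac f{\rho\,M(v-u)}\,dv\,,\quad J_u(t):=\int\mathcal J_u\,dx\,.
\]
Applying~\eqref{Entropy} and~\eqref{Pinsker} in the velocity variable, we get
\be{jP}
|j|^2\le2\,\rho\,\mathcal J_0\,,\quad|P|\le C\,\big(\sqrt{\rho\,\mathcal J_0}+\mathcal J_0\big)\,.
\ee
The \emph{free energy} $\mathcal F:=J_0+\op S[\rho]+\frac\gamma2\,\op W[\rho]$ satisfies, for $t_1\le t_2$,
\be{FreeEnergy}
\mathcal F(t_2)+\int_{t_1}^{t_2}\op D\,dt\le\mathcal F(t_1)\,,\quad\op D:=-\iint\op Lf\,\log\frac fM\,dx\,dv\,.
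\ee

\begin{lemma}\label{lem:D} We have $\op D\ge J_0$. For any $u\in\mathrm L^2(\rho\,dx)$, we have $J_0\le2J_u+\int|u|^2\rho$ and
\[
\op D\ge\tfrac12\,J_u+\int\big(2\,u\cdot j-|u|^2\rho\big)-C\int\min\big\{|u|^2,|u|^3\big\}\,\rho\,.
\]
\end{lemma}

\begin{proof} We fix $x$ and write $f=\rho\,g\,M$, $m=j/\rho$, $H_u=\mathcal J_u/\rho$ and $\op d=-\int\op L(gM)\log g\,dv$. Then
\[
H_0=H_u+u\cdot m-\tfrac12\,|u|^2\quad\mbox{and}\quad|m-u|^2\le2\,H_u\,,
\]
so that $H_0\le2H_u+|u|^2$. In case (a), $\op d=\int g\,|\nabla\log g-u|^2M+2\,u\cdot m-|u|^2$, and the integral is at least $2H_u$ by the Gaussian logarithmic Sobolev inequality.

In case (b), $\op L(gM)=(1-a)^{-1}M\,(\op Pg-g)$, where $\op P$ is the Ornstein-Uhlenbeck semigroup at time $\log(1/a)$. It contracts the relative entropy by the factor $a^2$. Hence
\[
\op d\ge(1+a)\,H_0+\frac1{1-a}\int\op Pg\,\log\frac{\op Pg}g\;M\ge H_0\,.
\]
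Since $u\cdot m\le2|u|^2+\frac12H_u$, we get $\op d\ge\frac12H_u+2\,u\cdot m-\frac52|u|^2$. This is enough unless $|u|$ is small. In that case, let $z:=-(1-a)\,u\cdot v$ and $\xi:=\min\{z,1\}$. Since $\op Pz=az$, Taylor's formula gives
\[
\op P\xi+1-e^\xi\ge(1-a)^2\,u\cdot v-q\,,\quad q:=\tfrac12\,z^2+C\min\big\{|u|^2\bangle v^2,|u|^3\bangle v^3\big\}\,.
\]
By~\eqref{Pinsker}, $\int q\,g\,M\le\frac12(1-a)^2|u|^2+C|u|^3+C|u|^2(\sqrt{H_0}+H_0)$. By~\eqref{Entropy} and the symmetry of $\op P$, $\int\op Pg\log(\op Pg/g)\,M\ge\int(\op P\xi+1-e^\xi)\,g\,M$. Collecting terms,
\[
\op d\ge(1+a)\,H_u+2\,u\cdot m-|u|^2-C\,|u|^3-C\,|u|\,H_0\,.
\]
We conclude with $H_0\le2H_u+|u|^2$.\end{proof}

\subsection{Moment estimates}

Let $X:=\int|x|^2\rho$, $Q:=\int x\cdot j$ and $K:=\iint|v|^2f$. Then
\[
X'=2\,Q\,,\quad Q'=K-\tfrac\gamma2-Q\,,\quad\big(K+\gamma\,\op W[\rho]\big)'=(1+a)\,(2-K)\,.
\]
With $\beta=4/(1+a)$, it follows that
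\be{Conservation}
X+2\,Q+\tfrac\beta2\,\big(K+\gamma\,\op W[\rho]\big)=\mathcal C_0+(4-\gamma)\,t\,,
\ee
where $\mathcal C_0$ is the initial value of the left-hand side. This identity holds for all $\gamma\in\R$, and $X+2Q+\frac\beta2K\ge0$.

More generally, if $\varphi(x)$ has a bounded Hessian, \eqref{Moments} gives
\begin{multline}\label{Virial}
\frac d{dt}\int(\varphi\,\rho+\nabla\varphi\cdot j)=\int\big(\Delta\varphi\,\rho+\nabla^2\varphi:P\big)\\
-\frac\gamma2\iint\frac{(\nabla\varphi(x)-\nabla\varphi(y))\cdot(x-y)}{|x-y|^2}\,\rho(x)\,\rho(y)\,.
\end{multline}
We shall use, for $\tau\ge1$, the test functions
\[
\psi_\tau(x):=|x|^2-4\,\tau\,g_\tau(x)\,,\quad g_\tau(x):=1-e^{-|x|^2/(4\tau)}\,.
\]
The function $\psi_\tau$ is comparable to $\min\{|x|^2,|x|^4/\tau\}$, and
\be{psi}
\nabla\psi_\tau=2\,x\,g_\tau\,,\quad(\Delta-\partial_\tau)\,\psi_\tau=8\,g_\tau\,,\quad|\nabla^2\psi_\tau|\le C\min\Big\{1,\frac{|x|^2}\tau\Big\}\,,\quad|\partial_\tau\nabla\psi_\tau|\le C\,\frac{|x|}\tau\,.
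\ee

\begin{lemma}\label{lem:Mom} If $\gamma=4$, then $K+|Q|+\Def[\rho]\le C$ and $\int_0^\infty J_0\,dt\le C$. If $\gamma<4$ and $R:=\sqrt{1+2t}$, then
\[
X=\big(2-\tfrac\gamma2\big)\,R^2+O(R^{3/2})\,,\quad K+\int\min\Big\{|x|^2,\frac{|x|^4}{R^4}\Big\}\,\rho\le C\log(2+t)\,.
\]
\end{lemma}

\begin{proof} By~\eqref{jP}, $K\le C(1+J_0)$. The case $\gamma=4$ follows from~\eqref{logHLS}, \eqref{FreeEnergy} and the equation for $Q$.

Let $\gamma<4$. Jensen's inequality gives $\op S[\rho]\ge-\log(\pi eX)$ and $\op W[\rho]\le\frac12\log(2X)$. If $\gamma\ge0$, we also have $\op S+\frac\gamma2\op W\ge(1-\frac\gamma4)\,\op S-C$. Thus~\eqref{logHLS} and~\eqref{FreeEnergy} imply
\[
K+|\op S[\rho]|+|\op W[\rho]|+\int_0^t\op D\le C\log(2+X)\,.
\]
Since $Q^2\le XK$, the estimates on $X$ and $K$ follow from~\eqref{Conservation}. Next, fix $t$ and let $\tau=R(t)^4$ and $Y:=\int\psi_\tau\,\rho$. By~\eqref{jP}, \eqref{Virial} and~\eqref{psi}, $(Y'+Y)'\le CX/\tau+C\,\op D$. Hence $Y'+Y\le C\log(2+t)$ on $[0,t]$, and the same bound holds for $Y(t)$.\end{proof}

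\subsection{A crude regularity estimate}

\begin{lemma}\label{lem:Av} For any $T\ge2$, we have
\[
\int_1^T\sup_{p\neq0}\,|p|^{-1/18}\,\|\rho(t,\cdot+p)-\rho(t)\|_1\,dt\le e^{CT}\,.
\]
\end{lemma}

\begin{proof} By Lemma~\ref{lem:Mom}, $K+X\le C(1+t)$. By~\eqref{HLS} and the interpolation inequality $\|\rho\|_2^2\le C\|f\|_\infty K$, we have $\|f\,\nabla V\|_2^2\le C\|f\|_\infty^2K$. Also $\|v\,f\|_2^2\le\|f\|_\infty K$. Multiply $f$ by a cut-off in time, equal to $1$ on $[1,T]$ and supported in $(0,T+1)$. By~\eqref{Linfty}, the resulting function $F$ satisfies
\[
\|F\|_{\mathrm L^2}+\|(\partial_t+v\cdot\nabla_x)F\|_{\mathrm L^2_{t,x}\mathrm H^{-2}_v}\le e^{CT}\,.
\]
The averaging lemma of~\cite{DL1} states that, for $\chi\in\mathrm C_c^\infty$, the left-hand side controls $\int F\chi\,dv$ in $\mathrm L^2_t\mathrm H^{1/6}_x$. By Galilean invariance, the constant is the same for all translates of $\chi$.

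Take a partition of unity $\chi(\cdot-k)$, $k\in\mathbb Z^2$, and let $B(t):=\sum_k\bangle k^{-3}\,\|\int f\,\chi(v-k)\,dv\|_{\mathrm H^{1/6}}$, so that $\int_1^TB\,dt\le e^{CT}$. Truncating $x$ and $v$ at a distance of order $L\ge1$, we obtain for $|p|\le1$
\[
\|\rho(t,\cdot+p)-\rho(t)\|_1\le C\,L^4\,|p|^{1/6}\,B(t)+C\,(K+X)\,L^{-2}\,.
\]
We choose $L=|p|^{-1/36}$. The case $|p|>1$ is trivial.\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A hypocoercivity estimate across scales}\label{Sec:Hypo}

In this section we show that, if the dissipation is small on a time interval, then at some time the density is close in entropy to a regular, almost stationary function.

\subsection{Rescaled variables and statement}

Given a positive function $R(t)$, let $y=x/R$, $ds=dt/R$, $u=R'y$ and $w=v-u$. We write $J:=J_u$ and set
\[
\tilde\rho:=R^2\rho\,,\quad\tilde\jmath:=R^2\!\int w\,f\,dv\,,\quad\tilde P:=R^2\!\int(w\otimes w-\op{Id})\,f\,dv\,,\quad\mathcal J:=R^2\mathcal J_u\,,
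\]
as functions of $(s,y)$. With $\nu:=R+R'$ and $\kappa:=R\,(R'+R'')$, \eqref{Moments} becomes
\be{Rescaled}
\partial_s\tilde\rho+\nabla\cdot\tilde\jmath=0\,,\quad\partial_s\tilde\jmath+\nabla\tilde\rho+\nabla\cdot\tilde P+\gamma\,\tilde\rho\,\nabla U_{\tilde\rho}+\kappa\,y\,\tilde\rho+\nu\,\tilde\jmath=0\,.
\ee
The bounds~\eqref{jP} hold for $(\tilde\rho,\tilde\jmath,\tilde P,\mathcal J)$, and $\int\mathcal J\,dy=J$.

Let $A\ge1$ be fixed and $N\ge2$. We use two choices of $R$:
\begin{itemize}
\item if $\gamma<4$, then $R=\sqrt{1+2t}$ and we set $\kappa_\star=1$;
\item if $\gamma=4$, then $R$ is a constant in $[N^{-A},A]$ and we set $\kappa_\star=0$.
\end{itemize}
A \emph{window} is a subinterval of $[N,2N]$ which has length one in the variable $s$, and on which
\be{Window}
\int\tilde\rho\,\big(\log_+\tilde\rho+\kappa_\star\,|y|^2\big)\,dy\le A\,.
\ee
On a window, $|\kappa-\kappa_\star|\le\kappa_\star/N$ and $\nu^2\le C(1+\kappa_\star N)$. Constants may now depend on~$A$.

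Let $\omega$ be the probability density proportional to $e^{-\bangle y}$. We define $\omega_\ell:=\ell^{-2}\omega(\cdot/\ell)$ and $g^\ell:=\omega_\ell*g$. This mollifier is chosen because $|\nabla\omega_\ell|\le\omega_\ell/\ell$ and $|\nabla^2\omega_\ell|\le C\omega_\ell/\ell^2$.

\begin{proposition}\label{prop:Main} Consider a window on which $\eps:=N\int J\,ds\le1$, and let $\ell=N^{-1/5}$. There is a time $t_*$ in the window such that $n:=\tilde\rho(t_*)^\ell$ satisfies
\be{Main1}
\op I[n]\le C\,,\quad J(t_*)\le C/N\,,\quad\op S[\tilde\rho(t_*)]\le\op S[n]+C\,\eps+C\,N^{-2/5}\,,
\ee
and
\be{Main2}
\nabla n+\gamma\,n\,\nabla U_n+\kappa_\star\,y\,n=r_1+r_2\,,\quad\int\frac{|r_1|^2}n\le C\,\kappa_\star\,\eps\,,\quad\|r_2\|_1\le C\,N^{-1/10}\,.
\ee
\end{proposition}

In the rest of this section we drop the tildes and let $s$ run over $[0,1]$. We set $\eta^2:=\int_0^1J\,ds=\eps/N$, fix $\chi\in\mathrm C_c^\infty(0,1)$ with $\int\chi^2=1$, and write $F:=\rho\,\nabla U_\rho$. We often use the Cauchy-Schwarz inequality in the form
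\be{CS}
|(\rho\,\xi)^\ell|^2\le\rho^\ell\,(\rho\,|\xi|^2)^\ell\,.
\ee

\subsection{Fisher information and entropy at a given scale}

\begin{lemma}\label{lem:Fisher} For any $\ell\in(0,1]$, we have $\int_0^1\chi^2\,\op I[\rho^\ell]\,ds\le C\,(1+\eta^2/\ell^2)$.
\end{lemma}

\begin{proof} Let $n=\rho^\ell$, so that $|\nabla\log n|\le1/\ell$, and let $\Lambda:=\int j^\ell\cdot\nabla\log n$. By~\eqref{Rescaled},
\[
\frac{d\Lambda}{ds}+\op I[n]=\int\frac{|\nabla\cdot j^\ell|^2}n-\int\nabla\log n\cdot\Big(\nabla\cdot P^\ell+\nu\,j^\ell+\kappa\,(y\rho)^\ell+\gamma\,F^\ell\Big)\,.
\]
From~\eqref{jP} and~\eqref{CS} we deduce that
\[
|j^\ell|+\ell\,|\nabla\cdot j^\ell|\le C\sqrt{n\,\mathcal J^\ell}\,,\quad\ell\,|\nabla\cdot P^\ell|\le C\,\Big(\sqrt{n\,\mathcal J^\ell}+\mathcal J^\ell\Big)\,,\quad\kappa^2\!\int\frac{|(y\rho)^\ell|^2}n\le C\,.
\]
Therefore $\Lambda^2\le C\,\op I[n]\,J$ and
\be{Lambda}
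\frac{d\Lambda}{ds}+\frac12\,\op I[n]\le C+C\,\big(\ell^{-2}+\nu^2\big)\,J+C\int\frac{|F^\ell|^2}n\,.
\ee
For the last term, we symmetrize:
\be{Sym}
F^\ell(z)=\frac12\iint\big(\omega_\ell(z-x)-\omega_\ell(z-y)\big)\,\frac{x-y}{|x-y|^2}\,\rho(x)\,\rho(y)\,dx\,dy\,.
\ee
The difference of the two mollifiers is at most $\min\{1,|x-y|/\ell\}$ times their sum. Hence $|F^\ell|\le2\,(\rho\,q)^\ell$ with $q:=(\ell+|\cdot|)^{-1}*\rho$, and
\[
\int\frac{|F^\ell|^2}n\le4\iiint\frac{\rho(x)\,\rho(y)\,\rho(z)}{(\ell+|x-y|)\,(\ell+|x-z|)}\le C\iiint\frac{n(x)\,n(y)\,n(z)}{|x-y|\,|x-z|}\le C\,\|n\|_2^2\,.
\]
The second inequality holds because $\omega_\ell$ gives a fixed mass to the ball of radius $\ell$, and the third one is~\eqref{HLS}. As in~\cite{BDP}, Sobolev's inequality in $\mathrm W^{1,1}$ and~\eqref{Window} give, for $B>1$,
\be{L2}
\|n\|_2^2\le2B+2\,\|(n-B)_+\|_2^2\le2B+C\,\op I[n]\int_{n>B}n\le2B+\frac C{\log B}\,\op I[n]\,.
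\ee
With $B$ large, the last term of~\eqref{Lambda} is at most $C+\frac14\,\op I[n]$. We multiply by $\chi^2$, integrate by parts in $s$, and use $2\,|\chi\chi'\Lambda|\le\frac18\,\chi^2\,\op I[n]+CJ$ and $\nu^2\eta^2\le C$.\end{proof}

\begin{lemma}\label{lem:Dyadic} Let $\rho\in\mathrm L^2$ be a probability density with finite second moment, $\ell>0$ and $\ell_k:=2^{-k}\ell$. Then $0\le\op S[\rho]-\op S[\rho^\ell]\le C\sum_{k\ge1}\ell_k^2\,\op I[\rho^{\ell_k}]$.
\end{lemma}

\begin{proof} Convolution decreases $\op S$, and $\op S[\rho^{\ell_k}]\to\op S[\rho]$. It is thus enough to prove that $\op S[n]-\op S[\rho^{2\sigma}]\le C\sigma^2\,\op I[n]$ for $n=\rho^\sigma$ and any $\sigma>0$. Since $n^{2\sigma}=(\rho^{2\sigma})^\sigma$, we have $\op S[\rho^{2\sigma}]\ge\op S[n^{2\sigma}]\ge\int n^{2\sigma}\log n$. Hence
\[
\op S[n]-\op S[\rho^{2\sigma}]\le\frac12\iint\omega_{2\sigma}(p)\,\big(n(y+p)-n(y)\big)\,\log\frac{n(y+p)}{n(y)}\,dy\,dp\,.
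\]
We conclude using $(b-b')\log(b/b')\le(4+|\log(b/b')|)\,(\sqrt b-\sqrt{b'})^2$, the bound $|\nabla\log n|\le1/\sigma$, and $\|\sqrt n(\cdot+p)-\sqrt n\|_2^2\le\frac14\,|p|^2\,\op I[n]$.\end{proof}

\subsection{Proof of Proposition~\ref{prop:Main}}

Let $\ell=N^{-1/5}$ and $n(s)=\rho(s)^\ell$. We start with the entropy. Since $\int\nabla\omega=0$, Lemma~\ref{lem:Av} and the bounds on $R$ give
\[
\int_0^1\ell_k^2\,\op I[\rho^{\ell_k}]\,ds\le\int_0^1\ell_k\,\|\nabla\rho^{\ell_k}\|_1\,ds\le\int_0^1\!\!\int\omega_{\ell_k}(p)\,\|\rho(\cdot+p)-\rho\|_1\,dp\,ds\le e^{CN}\,2^{-k/18}\,.
\]
We use this for $k>BN$, where $B$ is a large constant, and Lemma~\ref{lem:Fisher} for $k\le BN$. By Lemma~\ref{lem:Dyadic},
\[
\int_0^1\chi^2\,\big(\op S[\rho]-\op S[n]\big)\,ds\le C\,\big(\ell^2+N\eta^2+e^{-N}\big)\le C\,\big(\eps+N^{-2/5}\big)\,.
\]
Since $\eta\le\ell$, we also have $\int\chi^2\,\op I[n]\,ds\le C$. Markov's inequality for the measure $\chi^2ds$ provides a time $s_*$ at which~\eqref{Main1} holds.

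Next we compare $F^\ell$ with $n\,\nabla U_n$. With $\Gamma(x):=x/|x|^2$,
\[
\big(n\,\nabla U_n-F^\ell\big)(z)=\iint\omega_\ell(z-x)\,\big(\Gamma^\ell(z-y)-\Gamma(x-y)\big)\,\rho(x)\,\rho(y)\,dx\,dy\,.
\]
A pair with $|x-y|\le\ell$ contributes at most $C/\ell$ to the $\mathrm L^1$ norm in $z$, by $|\Gamma^\ell|\le C/\ell$ and the symmetrization~\eqref{Sym}. A pair with $|x-y|>\ell$ contributes at most
\[
\int(\omega_\ell*\omega_\ell)(p)\,|\Gamma(x-y+p)-\Gamma(x-y)|\,dp=\int\frac{(\omega_\ell*\omega_\ell)(p)\;|p|\,dp}{|x-y|\,|x-y+p|}\le\frac{C\,\ell}{|x-y|^2}\,.
\]
Passing from $\rho$ to $n$ as in Lemma~\ref{lem:Fisher}, and using Young's inequality and~\eqref{L2}, we get
\[
\|n\,\nabla U_n-F^\ell\|_1\le C\iint\frac{\ell\,\rho(x)\,\rho(y)}{(\ell+|x-y|)^2}\le C\sqrt\ell\iint\frac{n(x)\,n(y)}{|x-y|^{3/2}}\le C\sqrt\ell\;\big(1+\op I[n]\big)\,.
\]

Let $r(s):=\nabla n+\gamma\,n\,\nabla U_n+\kappa_\star\,y\,n$ and $r_0:=-\int\chi^2\,\nu\,j^\ell\,ds$. We mollify the second equation of~\eqref{Rescaled} and integrate it against $\chi^2ds$. This gives
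\[
\Big\|\int\chi^2\,r\,ds-r_0\Big\|_1\le C\,\Big(\frac\eta\ell+\sqrt\ell+\frac1N\Big)\le C\,N^{-1/10}\,.
\]
By the continuity equation, between any two times $n$ varies by at most $C\eta/\ell$ in $\mathrm L^1$, $\nabla n$ by at most $C\eta/\ell^2$ in $\mathrm L^1$, and $\nabla U_n$ by at most $C\eta/\ell^2$ in $\mathrm L^\infty$. Using $|\nabla U_n|\le C/\ell$ and~\eqref{Window}, we see that $r$ varies in $\mathrm L^1$ by at most $C\eta/\ell^2+C\sqrt{\eta/\ell}$. Therefore $\|r(s_*)-r_0\|_1\le CN^{-1/10}$.

If $\kappa_\star=0$, then $\|r_0\|_1\le C\eta$ and we take $r_1=0$. If $\kappa_\star=1$, let $\bar n:=\int\chi^2n\,ds$. By convexity, $\int|r_0|^2/\bar n\le C\eps$. We let $r_1$ be the restriction of $r_0$ to $\{n(s_*)\ge\bar n/2\}$. On the complement, $\bar n\le2\,|\bar n-n(s_*)|$, so that $\|r_0-r_1\|_1\le C\sqrt{\eta/\ell}$. This proves~\eqref{Main2}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
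\section{Intermediate asymptotics (proof of Theorem~\ref{thm:sub})}\label{Sec:Sub}

Here $\gamma<4$, $R=\sqrt{1+2t}$ and $u=x/R^2$.

\subsection{The free energy in self-similar variables}

The functional
\[
\mathcal E[n]:=\op S[n]+\tfrac\gamma2\,\op W[n]+\tfrac12\int|y|^2\,n
\]
is minimized by $n_\star$ (see Appendix~\ref{App:B}). We define
\[
\delta(t):=J_0+\mathcal E[\tilde\rho]-\mathcal E[n_\star]=\mathcal F+\big(2-\tfrac\gamma2\big)\log R+\frac X{2R^2}-\mathcal E[n_\star]\ge0\,.
\]
By Lemma~\ref{lem:Mom} and the Cauchy-Schwarz inequality, $\int\min\{|u|^2,|u|^3\}\,\rho\le CR^{-5/2}$. Then~\eqref{FreeEnergy} and Lemmas~\ref{lem:D} and~\ref{lem:Mom} give, in the sense of distributions,
\[
\frac d{dt}\Big(\mathcal F+\big(2-\tfrac\gamma2\big)\log R+\frac X{R^2}\Big)+\frac J2\le\frac{2-\gamma/2}{R^2}-\frac X{R^4}+C\,R^{-5/2}\le C\,R^{-5/2}\,.
\]
Since $X/R^2=2-\frac\gamma2+O(R^{-1/2})$, we obtain for $t_1\le t_2$
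\be{AlmostMono}
\delta(t_2)+\frac12\int_{t_1}^{t_2}J\,dt\le\delta(t_1)+C\,(1+t_1)^{-1/4}\,.
\ee
In particular $J$ is integrable, $\delta$ is bounded, and~\eqref{Window} holds at all times for some $A$.

\subsection{Decay of the free energy}

For large $N$, the interval $[N,2N]$ contains at least $c\sqrt N$ disjoint windows. Since $ds\le dt/\sqrt N$, one of them satisfies $\eps\le C\int_N^{2N}J\,dt$, and this tends to $0$. Let $t_*$ and $n$ be given by Proposition~\ref{prop:Main}.

The densities $n$ have bounded Fisher information and second moment, so they are relatively compact in $\mathrm L^p$ for $1\le p<\infty$. By~\eqref{Main2}, their limit points as $N\to\infty$ solve~\eqref{eq:profile}. Hence $n\to n_\star$ and $\tilde\rho(t_*)\rightharpoonup n_\star$, and Lemma~\ref{lem:Near} applies to both for large $N$.

Let $\Phi:=\gamma\,U_n+|y|^2/2$ and $\hat n:=e^{-\Phi}/\int e^{-\Phi}$. We claim that
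\be{Prox}
\op H[n|\hat n]\le C\,(\eps+\sigma)\quad\mbox{with}\quad\sigma:=N^{-1/20}\,.
\ee
Since $n$ is bounded in $\mathrm L^1\cap\mathrm L^4$, $\nabla U_n$ is bounded in $\mathrm C^{1/2}(\R^2)$. By mollifying at a large fixed scale, we can write $\gamma\,U_n$ as a bounded function plus a function whose Hessian has norm at most $1/2$. By the Bakry-\'Emery and Holley-Stroock criteria, $\hat n$ satisfies a logarithmic Sobolev inequality, uniformly in $N$. Now
\[
r_4:=\nabla n^\sigma+n^\sigma\,\nabla\Phi=r_1^\sigma+r_2^\sigma+r_3\,,\quad r_3:=n^\sigma\,\nabla\Phi-(n\,\nabla\Phi)^\sigma\,.
\]
By~\eqref{CS} and the regularity of $\nabla\Phi$, we have $\int(|r_1^\sigma|^2+|r_3|^2)/n^\sigma\le C(\eps+\sigma)$. We also have $\|r_2^\sigma\|_1\le C\sigma^2$ and $|r_4|\le(C/\sigma+|y|)\,n^\sigma$. Hence
\[
\int_{|y|\le1/\sigma}\frac{|r_4|^2}{n^\sigma}\le C\,(\eps+\sigma)\,,\quad\int_{|y|>1/\sigma}\frac{|r_4|^2}{n^\sigma}\le C\,\sigma^2\!\int\min\big\{R^2|y|^2,|y|^4\big\}\,n^\sigma\le C\,\sigma^2\log N\,,
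\]
where the last bound comes from Lemma~\ref{lem:Mom}. Thus $\op H[n^\sigma|\hat n]\le C(\eps+\sigma)$. Finally $|\int\Phi\,(n-n^\sigma)|\le C\sigma$, and $\op S[n]-\op S[n^\sigma]\le C\sigma^2$ by Lemma~\ref{lem:Dyadic}, since convolution decreases $\op I$. This proves~\eqref{Prox}.

By Lemma~\ref{lem:Near}, $\op H[n|n_\star]\le C(\eps+\sigma)$. By~\eqref{Main1} and $|\nabla\log n_\star|\le C+|y|$, the same bound holds for $\op H[\tilde\rho(t_*)|n_\star]$. Lemma~\ref{lem:D} gives $J_0(t_*)\le C/N$. Using Lemma~\ref{lem:Near} again, we get $\delta(t_*)\le C(\eps+\sigma)$. We apply~\eqref{AlmostMono} on $[t_*,2N]$ and on $[N,2N]$, and find
\be{Recursion}
\delta(2N)\le C\,\big(\delta(N)-\delta(2N)\big)+C\,N^{-c}\,,\quad\mbox{hence}\quad\delta(2N)\le\tfrac C{1+C}\,\delta(N)+N^{-c}\,.
\ee
By iteration and~\eqref{AlmostMono}, $\delta(t)\le C(1+t)^{-\zeta}$ for some $\zeta>0$. In particular $\tilde\rho(t)$ is a minimizing family for $\mathcal E$, so it converges weakly to $n_\star$. For large $t$, Lemma~\ref{lem:Near} gives
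\[
\op H[f|u_\star M]=J_0+\op H[\tilde\rho|n_\star]\le C\,\delta(t)\,.
\]
The left-hand side is bounded for all $t$ by~\eqref{Window} and~\eqref{AlmostMono}, which completes the proof.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The collapse rate at the critical mass (proof of Theorem~\ref{thm:crit})}\label{Sec:Crit}

Here $\gamma=4$ and $J=J_0$. We set $\lambda(t):=\lambda[\rho(t)]$, which is continuous, and $\delta(t):=J+\Def[\rho]$. By~\eqref{FreeEnergy} and~\eqref{Conservation},
\be{Crit}
\delta(t_2)+\int_{t_1}^{t_2}J\,dt\le\delta(t_1)\,,\quad X+\beta\log\lambda^2=\mathcal C_0-\beta-2\,Q-\tfrac\beta2\,K\,.
\ee
Since $K$ and $X'=2Q$ are bounded, $\bar\lambda:=\sup\lambda$ is finite and $|\log\lambda(t)-\log\lambda(t')|\le C$ if $|t-t'|\le1$. Our aim is a second relation between $X$ and $\lambda$.

\subsection{A duality formula}

\begin{lemma}\label{lem:First} Let $x_0(t)$ be given by Lemma~\ref{lem:Tight} applied to $\rho(t)$. Then $|x_0|+\int|x|\,\rho\le C$.
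\end{lemma}

\begin{proof} Let $m$ be the mass of $\rho$ outside the ball of center $x_0$ and radius $e^B\bar\lambda$. By Lemma~\ref{lem:Tight}, $m\le C/(B+\log(\bar\lambda/\lambda))$. For a large constant $B$, this implies $m\le1/2$ and, by~\eqref{Crit}, $mX\le C$. The exterior of the ball contributes at most $\sqrt{mX}$ to $\int|x|\,\rho$. Since $\int x\,\rho$ is bounded, so is $x_0$, and the result follows.\end{proof}

Fix $t>0$. For $s\in[0,t]$, which now denotes the original time, let $\tau:=1+t-s$ and $Y(s):=\int(\psi_\tau\,\rho+\nabla\psi_\tau\cdot j)$. By~\eqref{Virial} and~\eqref{psi},
\be{Duality}
Y(t)=Y(0)+\int_0^t\!\!\iint\Theta_\tau(x,y)\,\rho(s,x)\,\rho(s,y)\,dx\,dy\,ds+\mathcal R(t)\,,
\ee
where $\mathcal R(t):=\int_0^t\int(\nabla^2\psi_\tau:P-\partial_\tau\nabla\psi_\tau\cdot j)\,dx\,ds$ and
\[
\Theta_\tau(x,y):=2\,\big(g_\tau(x)+g_\tau(y)\big)-2\,\big(g_\tau(x)-g_\tau(y)\big)\,\frac{|x|^2-|y|^2}{|x-y|^2}\,.
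\]
By dominated convergence, $Y(0)\to0$ as $t\to+\infty$. By~\eqref{jP} and~\eqref{psi},
\begin{align}
|Y(t)-X(t)-2\,Q(t)|&\le C\int\min\{1,|x|^2\}\,\rho(t)+C\sqrt{J(t)}\,,\label{Yt}\\
|\mathcal R(t)|&\le C\int_0^t\sqrt{\frac{X\,J}\tau}\;ds+C\int_0^t\!\!\int\min\Big\{1,\frac{|x|^2}\tau\Big\}\,\mathcal J_0\,dx\,ds\,.\label{Rest}
\end{align}

\begin{lemma}\label{lem:Kernel} We have $|\Theta_\tau(x,y)|\le C\,|x|\,|y|/\tau$ and
\[
\iint\Theta_\tau(x,y)\,h_{\mu,0}(x)\,h_{\mu,0}(y)\,dx\,dy=\frac{\mu^2}\tau+O\Big(\frac{\mu^3}{\tau^{3/2}}\Big)\,.
\]
\end{lemma}

\begin{proof} By symmetry, let $|y|\le|x|$. If $|y|\ge|x|/2$, both terms of $\Theta_\tau$ are $O(|x|^2/\tau)$, because $0\le g_\tau(x)-g_\tau(y)\le(|x|^2-|y|^2)/(4\tau)$. Otherwise the fraction in $\Theta_\tau$ is $1+O(|y|/|x|)$, so that $\Theta_\tau=4\,g_\tau(y)+O(g_\tau(x)\,|y|/|x|)$. This proves the bound.

The angular average of $|x-y|^{-2}$ is $\big||x|^2-|y|^2\big|^{-1}$, so the angular average of $\Theta_\tau$ is $4\min\{g_\tau(x),g_\tau(y)\}$. The mass of $h_{\mu,0}$ in $\{|x|^2>\mu^2q\}$ is $(1+q)^{-1}$. Hence the integral is equal to
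\[
\frac{\mu^2}\tau\int_0^\infty\frac{e^{-\mu^2q/(4\tau)}}{(1+q)^2}\,dq\,,
\]
and we conclude with $0\le1-e^{-b}\le\sqrt b$.\end{proof}

By Lemmas~\ref{lem:First} and~\ref{lem:Kernel}, the double integral in~\eqref{Duality} is $O(1/\tau)$. Since $J$ is integrable, \eqref{Duality}--\eqref{Rest} give $X(t)\le C\log(2+t)+C\big(\log(2+t)\sup_{[0,t]}X\big)^{1/2}$. With~\eqref{Crit}, this yields the preliminary bounds
\be{Log}
X(t)\le C\log(2+t)\,,\quad\lambda(t)\ge(2+t)^{-C}\,.
\ee

\subsection{Decay of the free energy}

\begin{lemma}\label{lem:Decay} We have $\delta(t)\le C\,(1+t)^{-c}$.
\end{lemma}

\begin{proof} Let $N$ be a large integer. We split each interval $[k,k+1]\subset[N,2N]$, $k\in\mathbb N$, into $\lceil1/\lambda(k)\rceil$ equal parts. On each part we take for $R$ its length, which is comparable to $\lambda$. By Lemma~\ref{lem:Tight} and~\eqref{Log}, these parts are windows, with $A$ independent of $N$. One of them satisfies $\eps\le\int_N^{2N}J\,dt$. Let $t_*$ and $n$ be given by Proposition~\ref{prop:Main}.

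We move the origin of $y$ to $x_0(t_*)/R$. Then $\int n\log\bangle y\le C$ and $\int|y|\,n\le N^C$. By~\eqref{Main2} and Lemma~\ref{lem:Rigid}, there is $h=h_{\mu,z}$ with $|\log\mu|+|z|\le C$ and $\|n-h\|_1\le CN^{-c}$. Since $b\log b-b+1\le|b-1|\,(1+\log_+b)$, we have
\[
\op H[n|h]\le C\int|n-h|\,\big(1+\log_+n+\log\bangle y\big)\le C\,\|n-h\|_1\log N+C/N\,.
\]
In the last step we used $\|n\|_2\le C$ and $\log_+b\le\log L+b/L$, with $L$ a large power of $N$.

Since $\log h+4\,U_h$ is constant, $\Def[\tilde\rho]=\op H[\tilde\rho|h]+2\,\op W[\tilde\rho-h]\le\op H[\tilde\rho|h]$. Since $\log h$ is Lipschitz, \eqref{Main1} gives $\op H[\tilde\rho(t_*)|h]\le\op H[n|h]+C\eps+CN^{-1/5}$. Altogether,
\[
\delta(2N)\le\delta(t_*)\le C\,\eps+C\,N^{-c}\le C\,\big(\delta(N)-\delta(2N)\big)+C\,N^{-c}\,,
\]
and we iterate as in~\eqref{Recursion}.\end{proof}

It follows that $K\to2$ and $Q\to0$, so that by~\eqref{Crit}
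\be{Relation1}
X+\beta\log\lambda^2\to\mathcal C_0-2\,\beta\quad\mbox{as}\quad t\to+\infty\,.
\ee
For large $t$, Lemma~\ref{lem:Stab} provides $\mu(t)$ and $z(t)$ such that
\be{Close}
\op H[\rho|h_{\mu,z}]+\|\rho-h_{\mu,z}\|_1+|\log(\mu/\lambda)|\le C\,t^{-c}\,.
\ee
By Lemma~\ref{lem:First}, $z$ is bounded. For $L\ge1$ we have $\int|x|\,|\rho-h_{\mu,z}|\le L\,\|\rho-h_{\mu,z}\|_1+(X+C)/L$. By~\eqref{Log}, this is $O(t^{-c})$ if $L$ is a small power of $t$. Since $z=\int x\,h_{\mu,z}$ and $\int x\,\rho=O(e^{-t})$, we get $z=O(t^{-c})$. Treating the cases $|z|\le\mu$ and $|z|>\mu$ separately, we see that $\int|x|\,|h_{\mu,z}-h_{\mu,0}|\le C|z|$. Therefore
\be{Close1}
|z|+\int|x|\,|\rho-h_{\mu,0}|\le C\,t^{-c}\,.
\ee

We also have $\lambda(t)\to0$. Otherwise, along a sequence of times, $X$ would be bounded by~\eqref{Relation1} and $\rho$ would converge in $\mathrm L^1$ to some $h_{\mu,0}$ with $\mu>0$. This contradicts Fatou's lemma, because $h_{\mu,0}$ has an infinite second moment.

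\subsection{The equation for the scale}

We return to~\eqref{Duality}. By Lemma~\ref{lem:Kernel}, \eqref{Close} and~\eqref{Close1},
\[
\iint\Theta_\tau\,\rho(s,x)\,\rho(s,y)\,dx\,dy=\frac{\lambda(s)^2}\tau+O\Big(\frac{\lambda(s)^3}{\tau^{3/2}}+\frac{(1+s)^{-c}}\tau\Big)\,.
\]
Since $\lambda\to0$, the integral of the error over $[0,t]$ tends to $0$. By~\eqref{Yt} and~\eqref{Close1}, $Y(t)=X(t)+o(1)$. The second term of~\eqref{Rest} tends to $0$ by dominated convergence. We split the first term at $s=\sqrt t$, and bound it by
\[
C\sqrt{\log t}\;\Big(t^{-1/4}+\sqrt{\delta(\sqrt t)\,\log t}\,\Big)\,,
\]
which tends to $0$ by Lemma~\ref{lem:Decay}. We have proved that
\be{Relation2}
X(t)=\int_0^t\frac{\lambda(s)^2}{1+t-s}\,ds+o(1)\,.
\ee
By~\eqref{Relation1} and~\eqref{Relation2}, Lemma~\ref{lem:Volterra} applies to $p=\lambda^2$. Hence $\mu\sim\lambda\sim\lambda_\star$, and~\eqref{Relation1} gives the expansion of $X$. By~\eqref{Close1}, $z=o(\lambda_\star)$, so that $\log(h_{\mu,z}/h_{\lambda_\star,0})\to0$ uniformly on $\R^2$. Thus
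\[
\op H[f|h_{\lambda_\star,0}M]=J+\op H[\rho|h_{\mu,z}]+o(1)\to0\,,
\]
which completes the proof of Theorem~\ref{thm:crit}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Logarithmic Hardy-Littlewood-Sobolev inequalities}\label{App:A}

In this appendix, $\rho$ and $n$ are probability densities with a finite logarithmic moment.

\subsection{Coercivity and stability}

Related coercivity estimates can be found in~\cite{BCC}.

\begin{lemma}\label{lem:Tight} If $\Def[\rho]\le A$ and $\lambda=\lambda[\rho]$, there is $x_0\in\R^2$ such that
\[
\int\rho\,\Big(\log_+(\lambda^2\rho)+\log\Big\langle\frac{x-x_0}\lambda\Big\rangle\Big)\le C(A)\,.
\]
\end{lemma}

\begin{proof} After a translation and a dilation, every unit ball has mass at most $3/4$, with equality for $B_1$. Let $q(x):=\int\log_+(1/|x-y|)\,\rho(y)\,dy$. By Jensen's inequality,
\[
e^{5q(x)/2}-1\le\frac43\int_{|x-y|<1}|x-y|^{-15/8}\,\rho(y)\,dy\,,
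\]
so the integral of the left-hand side is bounded. Since $b\,b'\le b\log_+b+e^{b'}-1$ for $b$, $b'\ge0$, we get $2\int q\,\rho\le\frac45\int\rho\log_+\rho+C$. Keeping only the pairs with exactly one point in $B_1$, we find
\[
2\iint\log_+|x-y|\,\rho(x)\,\rho(y)\ge3\int\rho\log\bangle x-C\,.
\]
Comparing $\rho$ with $\bangle x^{-5/2}$, we find $\int\rho\log_+(1/\rho)\le\frac52\int\rho\log\bangle x+C$. Hence
\[
\Def[\rho]\ge\frac15\int\rho\log_+\rho+\frac12\int\rho\log\bangle x-C\,.
\]
Both integrals are therefore bounded, and so are $|\op W[\rho]|$ and $|\log\lambda|$.\end{proof}

E.~Carlen proved in~\cite[Theorem~1.3]{Carlen} that $\Def[\rho]\ge\frac18\inf_{\mu,z}\|\rho-h_{\mu,z}\|_1^2$. We need the following consequence.

\begin{lemma}\label{lem:Stab} If $\Def[\rho]$ is small enough, there are $\mu$ and $z$ such that
\[
\op H[\rho|h_{\mu,z}]+\|\rho-h_{\mu,z}\|_1+\big|\log(\mu/\lambda[\rho])\big|^2\le C\,\Def[\rho]^{1/2}\,.
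\]
\end{lemma}

\begin{proof} By Carlen's inequality and the invariances, we may assume that $\|\rho-h\|_1\le3\,\Def[\rho]^{1/2}$ with $h=h_{1,0}$. In Lemma~\ref{lem:Tight}, the first term then forces $\lambda\le C$, and the second one forces $\lambda\ge c$ and $|x_0|\le C$. Hence $\op H[\rho|h]\le C$.

The kernel $G(x,y):=\log(\bangle x\bangle y/|x-y|)$ is nonnegative, and $\int e^{G(x,y)}h(y)\,dy$ is bounded. By~\eqref{Entropy}, $\int G(x,y)\,(\rho+h)(y)\,dy$ is bounded too. Thus
\[
0\le-\op W[\rho-h]=\iint G(x,y)\,(\rho-h)(x)\,(\rho-h)(y)\le C\,\|\rho-h\|_1\,.
\]
We conclude with~\eqref{Pinsker} and the identities $\op H[\rho|h]=\Def[\rho]-2\,\op W[\rho-h]$ and $\log\lambda[\rho]=2\int\log\bangle x\,(\rho-h)+\op W[\rho-h]$.\end{proof}

\subsection{Approximate solutions of Liouville's equation}

Exact solutions were classified in~\cite{ChenLi}. We make the classical complex variable approach (see~\cite{CW}) quantitative.

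\begin{lemma}\label{lem:Rigid} Assume that $\op I[n]+\int n\log\bangle y\le A$ and $\|\nabla n+4\,n\,\nabla U_n\|_1\le\eta$. There are $\mu$ and $z$ such that $|\log\mu|+|z|\le C$ and $\|n-h_{\mu,z}\|_1\le C\,\eta^c$, where $C$ and $c$ depend only on $A$.
\end{lemma}

\begin{proof} We may assume that $\eta$ is small. The function $n$ is bounded in every $\mathrm L^p$, $p<\infty$. Hence $F:=e^{2U_n}$ satisfies $c\le F\le C\bangle y^2$, $|\nabla F|\le CF$ and $\Delta\log F=4\pi n$. We identify $\R^2$ with $\mathbb C$ and set $\partial:=\frac12(\partial_1-i\,\partial_2)$ and $\phi:=2\,\partial U_n=\frac1y*n$. The identity
\[
\frac1{(y-x)(y-x')}=\frac1{x-x'}\,\Big(\frac1{y-x}-\frac1{y-x'}\Big)
\]
shows that $\phi^2=\frac1y*(2\,n\,\phi)$. Therefore
\[
\partial^2F=F\,(\partial\phi+\phi^2)=F\,\Big(\frac1y*(\partial n+4\,n\,\partial U_n)\Big)\,,
\]
and $\|\partial^2F\|_{\mathrm L^{3/2}(B_L)}\le C\eta L^3$ for $L\ge1$. This controls the trace-free part of the Hessian of $F$.

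Ne\v cas' inequality~\cite{Necas} states that, on a ball, the $\mathrm L^p$ distance of a function to its mean is controlled by the $\mathrm W^{-1,p}$ norm of its gradient, for $1<p<\infty$. We apply it to the real function $\Delta F$, using $\partial\Delta F=4\,\bar\partial(\partial^2F)$. By the Poincar\'e and Sobolev inequalities, there is a real polynomial $q=q_2|y|^2+2\,q_1\cdot y+q_0$ such that $F-q$ has norm at most $C\eta L^k$ in $\mathrm W^{2,3/2}\cap\mathrm H^1\cap\mathrm L^\infty(B_L)$, for some numerical exponent $k$. After increasing $k$, and if $\eta L^k$ is small, we have $q\ge c$ on $B_L$ and
\[
\|4\pi n-\Delta\log q\|_{\mathrm L^1(B_L)}\le C\,\eta\,L^k\,,\quad\mbox{where}\quad\Delta\log q=\frac{4\,(q_0\,q_2-|q_1|^2)}{q^2}\,.
\]

We choose $L=\eta^{-1/(k+2)}$. A fixed ball carries half of the mass of $n$, and $c\le q\le C$ on this ball. Hence the coefficients of $q$ are bounded, $q_0q_2-|q_1|^2\ge c$ and $q_2\ge c$. This means that $\Delta\log q=4\pi\,h_{\mu,z}$ with $|\log\mu|+|z|\le C$. Since $n$ and $h_{\mu,z}$ have the same mass, $\|n-h_{\mu,z}\|_1\le C\eta L^k+CL^{-2}$.\end{proof}

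%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Inequalities near the self-similar profile}\label{App:B}

Let $\gamma<4$. As in Lemma~\ref{lem:Mom}, $\mathcal E[n]\ge c\int n\,(\log_+n+|y|^2)-C$. The sublevel sets of $\mathcal E$ are thus weakly compact in $\mathrm L^1$, and $\op W$ is weakly continuous on them. Minimizers exist and solve~\eqref{eq:profile}. The solution of~\eqref{eq:profile} is unique, hence radial. For $\gamma>0$ this is proved in~\cite{BDP,BKLN}. For $\gamma\le0$, two solutions satisfy $0\le\int(n_1-n_2)\log(n_1/n_2)=-\gamma\,\op W[n_1-n_2]\le0$. Consequently, minimizing sequences converge weakly to $n_\star$.

The next lemma is related to the spectral analysis of~\cite{CD}. We give a direct proof.

\begin{lemma}\label{lem:Gap} Let $\gamma\in(0,4)$. There is $b\in(0,1)$ such that $2\pi\gamma\int\phi^2\,n_\star\le(1-b)\,\|\nabla\phi\|_2^2$ whenever $\int\phi\,n_\star=0$.
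\end{lemma}

\begin{proof} By compactness, the best constant $\Lambda$ is achieved by a bounded solution of $-\Lambda\,\Delta\phi=2\pi\gamma\,n_\star\,\phi$, which we can take of the form $g(r)\cos(k\vartheta)$ in polar coordinates. Suppose that $\Lambda\ge1$. The function $\psi:=-(\log n_\star)'\ge r$ satisfies $(r\psi)'=r\,(2\pi\gamma\,n_\star+2)$.

If $k\ge1$, then $g$ vanishes at $0$ and at infinity. Since $-\psi''-\psi'/r+\psi/r^2=2\pi\gamma\,n_\star\,\psi$, we get
\[
0\ge\int_0^\infty\Big(g'^2+\frac{k^2}{r^2}\,g^2-2\pi\gamma\,n_\star\,g^2\Big)\,r\,dr\ge\int_0^\infty\psi^2\,\big|(g/\psi)'\big|^2\,r\,dr\,.
\]
So $g$ is proportional to $\psi$, which is impossible.

If $k=0$, then $m:=rg'$ solves $-\Lambda\,(m'/(rn_\star))'=2\pi\gamma\,m/r$. It is $O(r^2)$ at $0$ and $O(n_\star)$ at infinity. The function $m_1:=r^2n_\star$ solves $-(m_1'/(rn_\star))'=2\pi\gamma\,m_1/r+2r$. Expanding a square in the same way, we get
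\[
0\ge\int_0^\infty\Big(\frac{m'^2}{r\,n_\star}-2\pi\gamma\,\frac{m^2}r\Big)\,dr\ge\int_0^\infty\frac{2\,r\,m^2}{m_1}\,dr\,,
\]
which is again a contradiction.\end{proof}

\begin{lemma}\label{lem:Near} Let $n$ be a probability density with finite entropy and second moment, and let $\hat n$ be the probability density proportional to $e^{-\gamma U_n-|y|^2/2}$. If $|\op W[n-n_\star]|$ is small enough, then
\[
\op H[n|n_\star]\le C\,\op H[n|\hat n]\quad\mbox{and}\quad c\,\op H[n|n_\star]\le\mathcal E[n]-\mathcal E[n_\star]\le C\,\op H[n|n_\star]\,.
\]
\end{lemma}

\begin{proof} The case $\gamma=0$ is trivial. Otherwise let $\phi$ be $-\gamma\,U_{n-n_\star}$ minus its average with respect to $n_\star$, and set
\[
H:=\op H[n|n_\star]\,,\quad E:=\int\phi\,n=-\gamma\,\op W[n-n_\star]=\frac{\|\nabla\phi\|_2^2}{2\pi\gamma}\,,\quad\Psi(\theta):=\log\int e^{\theta\phi}\,n_\star\ge0\,.
\]
A direct computation and~\eqref{Entropy} give
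\[
\mathcal E[n]-\mathcal E[n_\star]=H-\tfrac12\,E\,,\quad\op H[n|\hat n]=H-E+\Psi(1)\,,\quad H\ge\theta\,E-\Psi(\theta)\,.
\]
Onofri's inequality~\cite{Onofri} reads $\log\int e^\xi\,h_{1,0}\le\int\xi\,h_{1,0}+\frac1{16\pi}\|\nabla\xi\|_2^2$. Since $n_\star\le Ch_{1,0}$, the function $\phi/\|\nabla\phi\|_2$ has bounded exponential moments with respect to $n_\star$. Hence $\int\phi^2n_\star\le C|E|$, and $\Psi(\theta)=\frac12\,\theta^2\int\phi^2n_\star+O(|E|^{3/2})$ for $|\theta|\le2$.

If $\gamma<0$, then $E\le0$, and a small negative $\theta$ gives $|E|\le CH$. If $\gamma>0$, we use Lemma~\ref{lem:Gap}. The choices $\theta=1$ and $\theta=1+b$ give respectively
\[
H\ge\tfrac{1+b}2\,E-O(E^{3/2})\quad\mbox{and}\quad\op H[n|\hat n]\ge\tfrac{b^2}2\,E-O(E^{3/2})\,.
\]
In both cases the conclusion follows.\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A nonlinear Volterra equation}\label{App:C}

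Let $k(t):=1/(1+t)$ and $(k*p)(t):=\int_0^tk(t-s)\,p(s)\,ds$. A memory term of this type also appears for~\eqref{eq:KS} in~\cite{DDDMW}. The positivity argument below is classical for log-convex kernels, see~\cite{Miller}.

\begin{lemma}\label{lem:Volterra} Let $p$ be positive and continuous on $[0,+\infty)$. If $k*p+\beta\log p$ has a finite limit as $t\to+\infty$, then $p(t)\sim\beta\log\log t/\log t$.
\end{lemma}

\begin{proof} Let $c_1$ be the limit, and define $\bar p(t)$ by $\bar p\,\log(2+t)+\beta\log\bar p=c_1$. Then $\bar p$ decreases, $\bar p\,\log(2+t)$ increases, and $\bar p\sim\beta\log\log t/\log t$. In particular $\bar p(s)=\bar p(t)\,(1+O(1/\log t))$ for $s\in[t/2,t]$, while $[0,t/2]$ contributes $o(1)$ to $k*\bar p$. Hence $k*\bar p=\bar p\,\log(2+t)+o(1)$, and $z:=k*(p-\bar p)$ satisfies
\be{zp}
z+\beta\log(p/\bar p)\to0\,.
\ee
It remains to prove that $z\to0$.

Let $b$ be the continuous solution of the linear Volterra equation $b+b*k'=k''+k'$. Integrating, we get $b*k=k'+k$. We multiply this by $k(t)$ and add it to the previous equation. Since $k'=-k^2$, this gives
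\[
b(t)=k(t)^3+\int_0^tb(s)\,k(t-s)\,\big(k(t-s)-k(t)\big)\,ds\,.
\]
Thus $b>0$, and $k(t)\int_0^tb\le(b*k)(t)\le k(t)$. The operator $\mathcal Aw:=w'+w-b*w$ therefore satisfies
\[
\mathcal Az=p-\bar p\,,\quad\mathcal Ak=0\,,\quad\mathcal A1\ge0\,.
\]

Fix $\eps>0$ and a sign. By~\eqref{zp}, there is $t_0$ such that $\pm z(t)\ge\eps$ implies $\pm(p-\bar p)(t)<0$ for $t\ge t_0$. Choose $B>0$ such that $w:=\pm z-\eps-B\,k$ is negative on $[0,t_0]$. At a first zero of $w$, we would have $w'\ge0$ and $b*w\le0$, hence $\mathcal Aw\ge0$. But at such a time $\mathcal Aw\le\pm(p-\bar p)<0$. So $w$ never vanishes and $|z|\le\eps+B\,k$, which proves that $z\to0$.\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
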